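\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\WP}{WP}
\DeclareMathOperator{\sys}{sys}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Str}{\mathcal{S}}
\newcommand{\HH}{\mathbb{H}}
\numberwithin{equation}{section}

\begin{document}

\title[Short curves along WP geodesics]{Subsurface coefficients and short curves along Weil-Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
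We prove that the projection of a Weil-Petersson (WP) geodesic to the curve complex of a proper subsurface moves only a bounded amount while the boundary of the subsurface is not short. So a large subsurface coefficient of the end invariant always produces short curves, as Brock, Masur and Minsky conjectured. No condition is imposed on the end invariant or on the subsurface. On a surface of complexity $\xi\geq 3$ we deduce the existence of closed geodesics, and of divergent rays with minimal filling ending lamination, along which $\xi-2$ curves are short at all large times. The number $\xi-2$ is optimal.

Two further results may be of use elsewhere: an exponential growth estimate for length-functions that remains valid in the thin part, proved in $\S$\ref{sec:growth}, and the absence of backtracking in the curve complex of every non-annular subsurface, proved in $\S$\ref{sec:itinerary}.
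\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Weil-Petersson (WP) metric on the Teichm\"uller space $\Teich(S)$ of a surface of finite type has negative curvature, but it is incomplete, and near its completion it is close to a product. There is no explicit description of the surfaces along a WP geodesic. It is therefore hard to predict the {\it itinerary} of a geodesic, that is, which curves become short along it, when, and in what order.

Brock, Masur and Minsky \cite{bmm1,bmm2} attached end invariants to WP geodesics and used them to characterize the geodesics that stay in a compact part of the moduli space. Modami \cite{mod} determined part of the itinerary for a restricted class of end invariants. He deduced that there are closed geodesics in every thin part of the moduli space, and divergent rays with minimal filling ending lamination \cite[Theorems 1.1 and 1.2]{mod}. In this paper we remove the restriction on the end invariant. One consequence is the sharp form of these two theorems. Let $\xi=\xi(S)$ be the number of curves in a pants decomposition, and let $\sys_k(x)$ be the length of the $k$-th shortest simple closed geodesic on $x$. Modami's theorems concern $\sys_1$.

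\begin{thm}\label{thm:closed}\textnormal{(Closed geodesics with many short curves)}
Let $\xi\geq 3$. For every $\epsilon>0$ there are infinitely many closed WP geodesics in the moduli space along which $\sys_{\xi-2}<\epsilon$ everywhere. On the other hand, there is $\epsilon_1(S)>0$ such that every closed WP geodesic contains a point where $\sys_{\xi-1}>\epsilon_1$.
\end{thm}

\begin{thm}\label{thm:div}\textnormal{(Divergent rays with many short curves)}
Let $\xi\geq 3$. Every point is the origin of uncountably many WP geodesic rays $r$ with minimal filling ending lamination such that $\sys_{\xi-2}(r(t))\to 0$ as $t\to\infty$. On the other hand, every ray with minimal filling ending lamination satisfies $\limsup_{t\to\infty}\sys_{\xi-1}(r(t))\geq\epsilon_1$.
\end{thm}

These are applications of a general result about subsurface coefficients. The end invariant of a WP geodesic is a pair $(\nu^-,\nu^+)$ of partial markings or laminations. The coefficient $d_Z(\nu^-,\nu^+)$ of a subsurface $Z$ is the distance between their projections to the curve complex of $Z$. The following conjecture originates in \cite{bmm1}; see \cite[Conjecture 1.3]{mod} for this form of it.

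\begin{conjecture}\label{conj}
For WP geodesics $g$ with end invariant $(\nu^-,\nu^+)$:
\begin{enumerate}
\item Given $\epsilon$, if $d_Z(\nu^-,\nu^+)$ is large enough then each curve of $\partial Z$ has infimal length at most $\epsilon$ along $g$.
\item Given $A$, a curve that becomes short enough along $g$ lies in the boundary of some $Z$ with $d_Z(\nu^-,\nu^+)>A$.
\end{enumerate}
\end{conjecture}

Minsky and Modami \cite[Theorem 1.3]{bottle} showed that part (2) is false. Part (1) has been proved in special cases. The Short Curve Theorem of \cite[Theorem 6.8]{mod} assumes that the end invariant is narrow, that the complement of $Z$ consists of annuli and three holed spheres, and that the coefficients inside $Z$ are bounded over a long stretch of a hierarchy path. The case where all proper non-annular coefficients are bounded is treated in \cite[\S 3]{bottle}; see also \cite{brmod}. In these results the constants depend on the assumed bounds. Our main theorem proves part (1) in general. We write $\ell_{\partial Z}$ for the total length of the curves in $\partial Z$.

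\begin{thm}\label{thm:short}\textnormal{(Short Curve)}
Given $\epsilon>0$ there is $A=A(S,\epsilon)$ with the following properties. Let $g$ be any WP geodesic in $\Teich(S)$, with end invariant $(\nu^-,\nu^+)$, and let $Z\subsetneq S$ be any subsurface, annular or not.
\begin{enumerate}
\item If $\ell_{\partial Z}(g(t))\geq\epsilon$ for all $t\in[a,b]$, then $d_Z(g(a),g(b))\leq A$.
\item If $a<t<b$ and both $d_Z(g(a),g(t))$ and $d_Z(g(t),g(b))$ exceed $A$, then $\ell_{\partial Z}(g(t))<\epsilon$.
\item If $d_Z(\nu^-,\nu^+)>A$, then $\ell_{\partial Z}(g(t))<\epsilon$ for some $t$.
\end{enumerate}
\end{thm}

Part (2) contains \cite[Theorem 6.8]{mod}: under the hypotheses there, \cite[\S 5.3 and Lemma 6.2]{mod} make both coefficients large. The earlier proofs rely on the stability of hierarchy paths in the pants graph, which fails in general because of quasi-flats. The following substitute holds for every geodesic.

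\begin{thm}\label{thm:nb}\textnormal{(No backtracking)}
There is $C=C(S)$ such that for every WP geodesic $g$ in $\Teich(S)$, every non-annular subsurface $Z\subseteq S$ and all $a\leq t\leq b$,
$$d_Z(g(a),g(t))+d_Z(g(t),g(b))\leq d_Z(g(a),g(b))+C.$$
\end{thm}

In particular WP geodesics project to uniform unparametrized quasi-geodesics in the curve complex of $S$. Theorems \ref{thm:short} and \ref{thm:nb} are WP counterparts of theorems of Masur-Minsky \cite{mm1} and Rafi \cite{rshort,rhyp} on Teichm\"uller geodesics. We make no claim about backtracking in an annulus while its core is short. We also obtain Conjecture 1.8(2) and Conjecture 1.9 of \cite{bmm1}.

\begin{cor}\label{cor:bmm}
\begin{enumerate}
\item Given $\epsilon>0$ there is $\epsilon'>0$ with the following property. Let $g$ be a bi-infinite WP geodesic whose ending laminations are those of a doubly degenerate hyperbolic manifold homeomorphic to $S\times\mathbb{R}$. Then every curve of length less than $\epsilon'$ in the manifold has length less than $\epsilon$ somewhere along $g$.
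\item If no curve has length tending to $0$ along a WP geodesic ray, then the ending lamination of the ray fills $S$.
\end{enumerate}
\end{cor}

The proof of Theorem \ref{thm:short} has two parts. Divide a geodesic into as few pieces as possible so that on each piece one curve has bounded length. The analytic part shows that every length-function grows exponentially in the number of pieces, however long the pieces are (Theorem \ref{thm:growth}). In the combinatorial part, let $Q$ be the largest distance that any subsurface projection moves while the boundary of that subsurface is not short. Induction on complexity bounds the contribution of one piece to $Q$. We then find a subsegment whose number of pieces is at least exponential in $Q$ and at most polynomial in $Q$. This bounds $Q$.

The analytic input is Wolpert's weighted Hessian estimate \cite{wolb}. The use of convexity to force curves to be short goes back to \cite{bmm1,bmm2}. Replacing a geodesic near a stratum by a geodesic in the stratum, in order to induct, is taken from \cite[Lemma 6.9]{mod}.

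\subsection{Outline of the paper}
Sections \ref{sec:cc} and \ref{sec:wp} contain background and preliminary lemmas on curve complexes and on the WP metric. Section \ref{sec:growth} proves the growth estimate. Section \ref{sec:itinerary} proves Theorem \ref{thm:short}(1),(2) and Theorem \ref{thm:nb}. Section \ref{sec:ends} passes to end invariants and proves Theorem \ref{thm:short}(3) and Corollary \ref{cor:bmm}. Section \ref{sec:examples} proves Theorems \ref{thm:closed} and \ref{thm:div}.

\section{Curve complexes and subsurface coefficients}\label{sec:cc}

\begin{notation}
Throughout, $S$ is connected and oriented, and $\xi=\xi(S)\geq1$. The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on $S$ and on the numerical parameters fixed at that point, never on a geodesic, a curve or a subsurface. We set $\{a\}_K=a$ if $a\geq K$ and $\{a\}_K=0$ otherwise.
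\end{notation}

\noindent{\bf Curves and subsurfaces:} We follow \cite{mm1,mm2}. A {\it curve} is an essential simple closed curve. A {\it subsurface} is connected, essential, and not a three holed sphere. Both are taken up to isotopy. For $W\subsetneq S$, the multi-curve $\partial W$ consists of the non-peripheral boundary curves of $W$; for an annulus it is the core. When we write $Z\subsetneq W$ for an annulus $Z$, its core is non-peripheral in $W$. A {\it marking} is a complete clean marking, regarded as a set of base curves and transversals.

The curve complex $\C(W)$ is Gromov hyperbolic. A curve {\it cuts} $W$ if its subsurface projection $\pi_W$ to $\C(W)$ is non-empty. The projection of a set of curves is the union of their projections. We let $d_W(a,b)$ be the diameter of $\pi_W(a)\cup\pi_W(b)$ in the $1$-skeleton. It is an integer and satisfies the triangle inequality. Other conventions change it by a bounded amount. Subsurfaces $Y$ and $W$ {\it overlap}, written $Y\pitchfork W$, if the boundary of each cuts the other.

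The coefficient $d_W(\alpha,\beta)$ is bounded in terms of $i(\alpha,\beta)$. We fix an integer $M=M(S)$ such that the projection of a multi-curve or a marking has diameter at most $M$, a family of pairwise non-overlapping subsurfaces has at most $M$ members, and the next two theorems hold. In them $a$ and $b$ are multi-curves or markings.

\begin{thm}\label{thm:beh}\textnormal{(Behrstock Inequality \cite{beh})}
If $Y\pitchfork W$ and $a$ cuts both, then $\min\{d_Y(a,\partial W),d_W(a,\partial Y)\}\leq M$.
\end{thm}

\begin{thm}\label{thm:bgi}\textnormal{(Bounded Geodesic Image \cite[Theorem 3.1]{mm2})}
Let $Z\subsetneq W$, and let $a$ and $b$ cut $Z$ with $d_Z(a,b)>M$. Then every geodesic in $\C(W)$ from $\pi_W(a)$ to $\pi_W(b)$ has a vertex that does not cut $Z$. In particular
$$d_W(a,\partial Z)+d_W(\partial Z,b)\leq d_W(a,b)+M.$$
\end{thm}

We need a weak form of one direction of the Choi-Rafi formula \cite{cr}, in the version for curves \cite[Theorem 2.10]{wat}.

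\begin{thm}\label{thm:cr}
For every sufficiently large $K$ there is $C$ such that any two intersecting curves satisfy
$\log i(\alpha,\beta)\leq C+C\sum_W\{d_W(\alpha,\beta)\}_K$, where $W\subseteq S$ ranges over the subsurfaces cut by both.
\end{thm}

The next lemma is the usual count of the domains of a hierarchy.

\begin{lem}\label{lem:count}
Let $a,b$ be curves or markings and $D\geq1$. Suppose that $d_W(a,b)\leq D$ for all proper non-annular $W$ cut by both. Then the number of subsurfaces $V$ cut by both with $d_V(a,b)>M$ is at most $CD^{\xi-1}(1+d_S(a,b))$, where $C=C(S)$.
\end{lem}

\begin{proof}
We build a tree of subsurfaces with root $S$. For a non-annular node $W$, fix a geodesic in $\C(W)$ from $\pi_W(a)$ to $\pi_W(b)$. For each of its vertices $v$, consider the annulus about $v$ and the components of $W\setminus v$ that are not three holed spheres. Those cut by both $a$ and $b$ are the children of $W$. There are at most $3(d_W(a,b)+1)$ children, and the tree has depth at most $\xi$. So it has at most $CD^{\xi-1}(1+d_S(a,b))$ nodes. By Theorem \ref{thm:bgi}, if $d_V(a,b)>M$ and $V$ is properly contained in a node, then $V$ is contained in a child of that node. Hence $V$ is a node.
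\end{proof}

\noindent{\bf Excess:} For markings $x,z,y$ we measure backtracking by
$$e_W(x,z,y)=d_W(x,z)+d_W(z,y)-d_W(x,y).$$
The triangle inequality gives
\begin{equation}\label{eq:excess}
0\leq e_W(x,z,y)\leq 2\min\{d_W(x,z),d_W(z,y)\}.
\end{equation}

\begin{lem}\label{lem:center}
Let $Z\subsetneq S$ and $\alpha\in\partial Z$. Suppose that $d_Z(x,z)>2M$ and $d_Z(z,y)>2M$. Then every subsurface $W$ cut by $\alpha$ satisfies
$$d_W(\alpha,z)\leq \tfrac12 e_W(x,z,y)+2M.$$
\end{lem}

\begin{proof}
Since $\alpha$ cuts $W$, either $Z\subsetneq W$ or $Z\pitchfork W$. In the first case apply Theorem \ref{thm:bgi} to $(x,z)$ and to $(z,y)$, and add:
$$d_W(x,\alpha)+d_W(\alpha,y)+2d_W(\alpha,z)\leq d_W(x,z)+d_W(z,y)+2M.$$
The first two terms add up to at least $d_W(x,y)$, which gives the bound.

In the second case we may assume $d_W(z,\partial Z)>M$. Theorem \ref{thm:beh} gives $d_Z(z,\partial W)\leq M$, so $d_Z(x,\partial W)>M$ and $d_Z(y,\partial W)>M$. Applying the theorem again, $d_W(x,\alpha)\leq M$ and $d_W(y,\alpha)\leq M$. Thus $e_W(x,z,y)\geq 2d_W(\alpha,z)-4M$.
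\end{proof}

\section{The Weil-Petersson metric and its completion}\label{sec:wp}

\noindent{\bf Collars and Bers markings:} We refer to \cite{buser}. A simple closed geodesic of length $l$ has an embedded collar of radius $w(l)$, where $\sinh w(l)\sinh(l/2)=1$. Disjoint curves have disjoint collars. Any other simple closed geodesic meets the open collar in arcs that go from side to side and cross the core once. Every $x\in\Teich(S)$ has a {\it Bers pants decomposition}, whose curves have length at most $L_S$. More generally, a multi-curve of bounded length extends to a pants decomposition of bounded length. Adding shortest transversals to a Bers pants decomposition gives a {\it Bers marking} $\mu(x)$. In subsurface coefficients we write $x$ for $\mu(x)$.
\medskip

\noindent{\bf The completion:} See \cite{masur,dw,wols}. The WP completion $\overline{\Teich(S)}$ is a $\CAT(0)$ space with compact quotient by $\Mod(S)$. In particular, the distance between two constant speed geodesics is a convex function of time. The stratum $\Str(\sigma)$ of surfaces pinched exactly along the multi-curve $\sigma$ is convex. It is isometric to the product of the Teichm\"uller spaces of the components of $S\setminus\sigma$, and Dehn twists about $\sigma$ fix it pointwise. By \cite[Corollary 4.10]{wolb},
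\begin{equation}\label{eq:diststr}
d_{\WP}(x,\Str(\sigma))\leq (2\pi\ell_\sigma(x))^{1/2}.
\end{equation}
Brock's theorem \cite{br} and the distance formula \cite[Theorem 6.12]{mm2} give, for every large $K$,
\begin{equation}\label{eq:dsf}
d_{\WP}(x,y)\leq C+C\sum_{W\text{ non-annular}}\{d_W(x,y)\}_K.
\end{equation}
Geodesics have unit speed unless we say otherwise.
\medskip

\noindent{\bf Length-functions:} The length of a closed geodesic is strictly convex along WP geodesics \cite{woln,wolb}. The closed geodesic need not be simple; see \cite{wolf}, or pass to a finite cover in which it has a simple lift. Length-functions of curves extend continuously to the completion, with values in $[0,\infty]$. The gradient of $\ell_\gamma$ is uniformly bounded where $\ell_\gamma$ is bounded \cite[\S 1.2]{wolb}. So for all $H,e>0$ there is $r(H,e)>0$ such that, in $\overline{\Teich(S)}$,
\begin{equation}\label{eq:grad}
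\ell_\gamma(x)\leq H\ \text{ and }\ d_{\WP}(x,y)\leq r(H,e)\quad\Longrightarrow\quad \ell_\gamma(y)\leq\ell_\gamma(x)+e .
\end{equation}

We now fix $B=L_S+1$. We also fix $\epsilon_0>0$ so small that a curve of length at most $\epsilon_0$ belongs to every Bers pants decomposition, and
\begin{equation}\label{eq:eps0}
3(2\pi\xi\epsilon_0)^{1/2}\leq r(2B,1).
\end{equation}

\subsection{Projections of points}

\begin{lem}\label{lem:proj}
Let $x\in\Teich(S)$, $W\subseteq S$ and $0<\epsilon\leq\epsilon_0$.
\begin{enumerate}
\item If $\beta$ cuts $W$ and $\ell_\beta(x)\leq H$, then $d_W(x,\beta)\leq C(H)$.
\item Unless $W$ is an annulus whose core is shorter than $\epsilon$ at $x$, it is cut by a curve of length at most $H_\epsilon$ that crosses no curve shorter than $\epsilon$. Here $H_\epsilon$ depends only on $S$ and $\epsilon$.
\item If $W$ is non-annular, or if $\ell_{\partial W}\geq\epsilon$ along the geodesic from $x$ to $y$, then $d_W(x,y)\leq C(1+d_{\WP}(x,y))$. In the first case $C$ depends only on $S$.
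\end{enumerate}
\end{lem}

\begin{proof}
A base curve of $\mu(x)$ cuts $W$ unless $W$ is the annulus about a base curve $\gamma$. In that case the transversal of $\gamma$ cuts $W$ and crosses no other base curve, and its length is bounded in terms of a lower bound for $\ell_\gamma(x)$. This proves (2). In (1), if $W$ is an annulus then the collar lemma bounds the length of its core from below in terms of $H$. So in all cases a curve of $\mu(x)$ of bounded length cuts $W$, and this curve has bounded intersection number with $\beta$. For (3), divide the geodesic into steps of length at most $r(H_\epsilon,1)$, taking $\epsilon=\epsilon_0$ in the non-annular case. Then apply (2), (\ref{eq:grad}) and (1) to each step.
\end{proof}

\begin{lem}\label{lem:stratum}\textnormal{(Approximation in a stratum)}
Given $0<\epsilon\leq\epsilon_0$ there are $0<\delta<\epsilon$ and $C$ with the following property. Let $g:[a,b]\to\Teich(S)$ be a geodesic along which $\ell_\sigma\leq\epsilon_0$, and let $Y$ be a component of $S\setminus\sigma$ with $\xi(Y)\geq1$. There is a constant speed WP geodesic $g_Y:[a,b]\to\Teich(Y)$, possibly constant, such that for all $t$:
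\begin{enumerate}
\item $d_Y(g(t),g_Y(t))\leq C$.
\item Suppose that $\ell_\sigma\leq\delta$ along $g$, that $W\subsetneq Y$, and that $\ell_{\partial W}(g(t))\geq\epsilon$. Then $d_W(g(t),g_Y(t))\leq C$, and the boundary of $W$ in $Y$ has length at least $\epsilon/2$ at $g_Y(t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $l$ be the maximum of $\ell_\sigma$ along $g$. By (\ref{eq:diststr}) there are points of $\Str(\sigma)$ within $3\sqrt l$ of the two ends of $g$. The geodesic $g':[a,b]\to\Str(\sigma)$ between them satisfies $d_{\WP}(g(t),g'(t))\leq3\sqrt l$. Let $g_Y$ be its component in $\Teich(Y)$.

The base of $\mu(g(t))$ contains $\sigma$, and hence a curve inside $Y$. By (\ref{eq:grad}) and (\ref{eq:eps0}) this curve has length at most $B$ at $g_Y(t)$. Lemma \ref{lem:proj}(1), applied in $S$ and in $Y$, gives (1).

Choose $\delta<\epsilon$ with $3\sqrt\delta\leq\min\{r(H_\epsilon,1),r(\epsilon,\epsilon/2\xi)\}$. The first assertion of (2) follows in the same way, using the curve from Lemma \ref{lem:proj}(2), which lies in $Y$. If the second failed, then $\ell_{\partial W}(g'(t))<\epsilon/2$, and (\ref{eq:grad}) would give $\ell_{\partial W}(g(t))<\epsilon$.
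\end{proof}

Given $\epsilon$, a curve $\alpha$ and a point $x$, let $\mathcal{W}(\alpha,x)$ be the set of subsurfaces cut by $\alpha$, including $S$, other than the annuli whose cores are shorter than $\epsilon$ at $x$. Put
$$\Sigma_K(\alpha,x)=\sum_{W\in\mathcal{W}(\alpha,x)}\{d_W(\alpha,x)\}_K .$$
This sum does not bound $\ell_\alpha(x)$, because it sees neither the depth of the thin collars of $x$ nor the twisting in them. A small WP displacement removes both.

\begin{lem}\label{lem:untwist}\textnormal{(Untwisting)}
Given $0<\epsilon\leq\epsilon_0$ and $K\geq1$ there is $C$ such that for every $\alpha$ and $x$ there is $x'\in\Teich(S)$ with
$$d_{\WP}(x,x')\leq r(2B,1)\quad\text{and}\quad \log\ell_\alpha(x')\leq C(1+\Sigma_K(\alpha,x)).$$
\end{lem}

\begin{proof}
Let $\sigma$ consist of the curves shorter than $\epsilon$ at $x$, and let $r_0=(2\pi\xi\epsilon_0)^{1/2}$. Since $\overline{\Teich(S)}/\Mod(S)$ is compact, there is $x_1\in\Teich(S)$ within $\min\{r_0,r(H_\epsilon,1)\}$ of $x$ with $\sys_1(x_1)\geq c$.

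The powers of the Dehn twist about $\gamma$ act coarsely transitively on the annular complex of $\gamma$. Products of twists about the other curves of $\sigma$ move its vertices a bounded amount. So there is a product $T$ of twists about $\sigma$ such that $x'=Tx_1$ satisfies $d_\gamma(\alpha,x')\leq C$ for each $\gamma\in\sigma$ crossed by $\alpha$. As $T$ fixes $\Str(\sigma)$, (\ref{eq:diststr}) gives $d_{\WP}(x,Tx)\leq2r_0$. Hence $d_{\WP}(x,x')\leq3r_0\leq r(2B,1)$.

Let $W\in\mathcal{W}(\alpha,x)$ and let $\beta$ be the curve given by Lemma \ref{lem:proj}(2). It is fixed by $T$, so $\ell_\beta(x')=\ell_\beta(x_1)\leq H_\epsilon+1$. Thus $d_W(x,x')\leq C$ by Lemma \ref{lem:proj}(1).

We have shown that $d_W(\alpha,x')\leq d_W(\alpha,x)+C$ for $W\in\mathcal{W}(\alpha,x)$, and that $d_W(\alpha,x')\leq C$ for the other subsurfaces cut by $\alpha$. Apply Theorem \ref{thm:cr} to $\alpha$ and each curve of $\mu(x')$, with a threshold larger than $K+C$. This gives $\log i(\alpha,\mu(x'))\leq C(1+\Sigma_K(\alpha,x))$. Finally $\ell_\alpha(x')\leq C\,i(\alpha,\mu(x'))$, by compactness of the thick part of the moduli space and of $\mathcal{PML}(S)$.
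\end{proof}

\section{Growth of length-functions along geodesic segments}\label{sec:growth}

In the thick part of $\Teich(S)$ one has $\ddot\ell_\alpha\geq c\,\ell_\alpha$, so lengths grow exponentially in time. This fails in the thin part, where the portion of the surface carrying $\alpha$ may move arbitrarily slowly. In this section we recover exponential growth by counting pieces instead of time.

\subsection{The local speed of a deformation}
Let $g$ be a WP geodesic and write $g(t)=\HH/\Gamma$. Let $\psi$ be the harmonic Beltrami differential representing $\dot g(t)$. Define a function $\rho\geq0$ on the surface $g(t)$ by
$$\rho(q)^2=\int_{\HH}|\psi(p)|^2e^{-2d(p,q)}\,dA(p).$$
We use two formulas from \cite[\S 1.2 and \S 2.3]{wolb}. Let $\beta$ be a closed geodesic, $\tilde\beta$ a lift, and $X_\beta$ the corresponding annular cover. Gardiner's formula for the differential of length gives
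\begin{equation}\label{eq:gardiner}
|\dot\ell_\beta|\leq\frac2\pi\int_{X_\beta}|\psi(p)|\operatorname{sech}^2d(p,\tilde\beta)\,dA(p).
\end{equation}
For simple $\beta$, Wolpert's lower bound for the Hessian, unfolded to $X_\beta$, is
\begin{equation}\label{eq:hessian}
\ddot\ell_\beta\geq\frac1{3\pi}\int_{X_\beta}|\psi(p)|^2e^{-2d(p,\tilde\beta)}\,dA(p).
\end{equation}

\begin{lem}\label{lem:rho}
The following hold with universal constants.
\begin{enumerate}
\item $\rho(q')\leq e^{d(q,q')}\rho(q)$ for all $q,q'$.
\item $\ddot\ell_\alpha\geq c\int_\alpha\rho^2\,ds$ for every simple closed geodesic $\alpha$.
\item $|\dot\ell_\beta|\leq C\int_{\beta'}\rho\,ds$ for every closed geodesic $\beta$ and every rectifiable loop $\beta'$ freely homotopic to it.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the triangle inequality. If $q\in\tilde\beta$ is at distance $s$ from the foot of $p$, then $\cosh d(p,q)=\cosh d(p,\tilde\beta)\cosh s$. So $\int_{\tilde\beta}e^{-2d(p,q)}ds(q)$ is comparable to $e^{-2d(p,\tilde\beta)}$. By Fubini's theorem, for a $\Gamma$-invariant function $F\geq0$ the integrals
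$$\int_{X_\beta}F(p)e^{-2d(p,\tilde\beta)}dA(p)\quad\text{and}\quad\int_\beta\int_{\HH}F(p)e^{-2d(p,q)}dA(p)\,ds(q)$$
are comparable. With $F=|\psi|^2$, (\ref{eq:hessian}) gives (2). With $F=|\psi|$, (\ref{eq:gardiner}) and the Cauchy-Schwarz inequality give $|\dot\ell_\beta|\leq C\int_\beta\rho\,ds$.

Now lift $\beta'$ to a loop in $X_\beta$. The nearest point projection maps it onto the core. At distance $u$ from the core the projection multiplies lengths by at most $1/\cosh u$, and by (1) it multiplies $\rho$ by at most $e^u$. Hence $\int_\beta\rho\,ds\leq2\int_{\beta'}\rho\,ds$, which proves (3).
\end{proof}

\begin{definition}\textnormal{(Quiet interval)}
Let $\ell$ be a smooth convex function. An interval $[u,v]$ is {\it $\eta$-quiet} for $\ell$ if, possibly after reversing the direction of time,
$$\int_u^v(t-u)\ddot\ell(t)\,dt\leq\eta.$$
On a quiet interval we always use a direction of time for which this holds. Its subintervals are then quiet in the same direction.
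\end{definition}

\begin{lem}\label{lem:quiet}
\begin{enumerate}
\item If $0\leq\ell\leq H$ on $[a,b]$, then $[a,b]$ can be divided into at most $2H/\eta+2$ intervals that are $\eta$-quiet.
\item If $[u,v]$ is $\eta$-quiet and $h$ is a smooth convex function with $\dot h^2\leq\Lambda\ddot\ell$ on $[u,v]$, then $h(v)\leq h(u)+\sqrt{2\Lambda\eta}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have
$$\int_a^b\min\{t-a,b-t\}\,\ddot\ell(t)\,dt=\ell(a)+\ell(b)-2\ell(\tfrac{a+b}2)\leq2H.$$
Divide each half of $[a,b]$ into intervals that contribute at most $\eta$ to this integral, and reverse time on the second half. This proves (1).

By convexity $h(t)-h(u)\leq(t-u)\dot h(t)$. So the derivative of the function $\max\{h(t)-h(u),0\}^2$ is at most $2(t-u)\dot h(t)^2\leq2\Lambda(t-u)\ddot\ell(t)$. Integrating gives (2).
\end{proof}

\subsection{Segments with a curve of bounded length}

\begin{prop}\label{prop:bounded}
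Given $H,\delta>0$ there is $n$ with the following property. Suppose that some curve has length at most $H$ along a geodesic $g:[a,b]\to\Teich(S)$. Then $[a,b]$ can be divided into at most $n$ intervals, each of which either has length at most $1$ or has a curve of length at most $\delta$ throughout.
\end{prop}

\begin{proof}
We prove this for a non-empty multi-curve $\sigma$ with $\ell_\sigma\leq H$ along $g$, for all $H$, by downward induction on the number of its components. If $\sigma$ is a pants decomposition, then $\Str(\sigma)$ is a point, and (\ref{eq:diststr}) gives $b-a\leq2(2\pi H)^{1/2}$.

Otherwise, for each $\gamma\in\sigma$ set aside the interval where $\ell_\gamma\leq\delta$. At most $\xi+1$ intervals remain, on which all curves of $\sigma$ have length at least $\delta$. Divide them into boundedly many intervals that are $\eta$-quiet for $\ell_\sigma$, where $\eta=\eta(H,\delta)$ is chosen below. Let $[u,v]$ be one of these.

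Extend $\sigma$ to a pants decomposition of total length at most $H'=H'(H)$ at $g(u)$. Since $S$ is connected, one of its pairs of pants has a cuff $\gamma\in\sigma$ and a non-peripheral cuff $\gamma'\notin\sigma$. Let $h$ be the total length of the cuffs of this pair of pants. As long as $h\leq H'+1$, each cuff is freely homotopic to a loop of length at most $C(H',\delta)$ based on $\gamma$, because $\ell_\gamma\geq\delta$. Lemma \ref{lem:rho} then gives
$$\dot h^2\leq C\max_\gamma\rho^2\leq\Lambda\ddot\ell_\gamma\leq\Lambda\ddot\ell_\sigma,\qquad\Lambda=\Lambda(H,\delta).$$
Choose $\eta$ with $2\Lambda\eta<1$. By Lemma \ref{lem:quiet}(2), $h$ never reaches $H'+1$ on $[u,v]$. So $\sigma\cup\gamma'$ has length at most $H+H'+1$ on $[u,v]$, and the inductive hypothesis applies there.
\end{proof}

\subsection{Exponential growth}
A long curve $\alpha$ may have nearly all of its length inside thin collars. We need to know that on a quiet interval this length cannot move elsewhere. For a multi-curve $\sigma$ not containing $\alpha$, let $m_\sigma(x)$ be the length of the part of the geodesic $\alpha$ that lies outside the collars of $\sigma$ on $x$. We approximate $m_\sigma$ by a convex function. Length estimates of this kind appear in \cite{crs}.

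\begin{lem}\label{lem:mass}
There is $C=C(S)$ with the following property. For any $\alpha$ and $\sigma$ as above there is a smooth convex function $h_\sigma$ on $\Teich(S)$ such that, at points where all curves of $\sigma$ have length at most $B$,
$$|h_\sigma-m_\sigma|\leq C\,i(\alpha,\sigma)\qquad\text{and}\qquad\dot h_\sigma^2\leq C\,\ell_\alpha\ddot\ell_\alpha$$
along every geodesic. If $\sigma$ is a pants decomposition, then also $m_\sigma\leq C\,i(\alpha,\sigma)$ at these points.
\end{lem}

\begin{proof}
By Lemma \ref{lem:rho}(2) and the Cauchy-Schwarz inequality, the derivative bound follows from
\begin{equation}\label{eq:hdot}
|\dot h_\sigma|\leq C\int_\alpha\rho\,ds .
\end{equation}
If $i(\alpha,\sigma)=0$, take $h_\sigma=\ell_\alpha=m_\sigma$. Otherwise $\sigma$ cuts $\alpha$ into $i(\alpha,\sigma)$ arcs. A lift of such an arc $a$ joins disjoint lifts $\tilde\gamma_1,\tilde\gamma_2$ of curves $\gamma_1,\gamma_2\in\sigma$. Let $D$ be the distance between these lifts. Choose generators $T_1,T_2$ of their stabilizers that translate toward the same side of the common perpendicular. The conjugacy class $\beta_a$ of $T_1T_2$, up to inversion, does not depend on the metric. With $l_j=\ell_{\gamma_j}$,
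\begin{equation}\label{eq:trace}
\cosh\frac{\ell_{\beta_a}}2=\cosh\frac{l_1}2\cosh\frac{l_2}2+\sinh\frac{l_1}2\sinh\frac{l_2}2\cosh D .
\end{equation}
Define $h_\sigma=\frac12\sum_a\ell_{\beta_a}$.

The class $\beta_a$ is represented by the loop that goes around $\gamma_1$, along $a$, around $\gamma_2$, and back along $a$. Since $l_j\leq B$ and $a$ has length at least $2w(B)$, Lemma \ref{lem:rho}(1) gives $\int_{\gamma_j}\rho\,ds\leq C\int_a\rho\,ds$. So Lemma \ref{lem:rho}(3) gives $|\dot\ell_{\beta_a}|\leq C\int_a\rho\,ds$. Summing over $a$ proves (\ref{eq:hdot}).

Let $w_j=w(l_j)\geq w(B)$. Then $\sinh(l_j/2)$ is comparable to $e^{-w_j}$, and $D\geq w_1+w_2$. So (\ref{eq:trace}) gives
$$\tfrac12\ell_{\beta_a}=D-w_1-w_2+O(1).$$
We check that the part of $a$ outside the collars has the same length up to $O(1)$. Let $U_1,U_2$ be the lifted open collars, which are convex and disjoint. Let $[p,q]$ and $[p_0,q_0]$ be the parts of the lift of $a$ and of the common perpendicular that run from $\partial U_1$ to $\partial U_2$. The path $[p,q]\cup[q,q_0]\cup[q_0,p_0]$ avoids $U_1$. Along a geodesic segment avoiding $U_1$, the function $f=\sinh d(\cdot,\tilde\gamma_1)$ satisfies $f''=f$. Hence $f(s)\geq\sinh w_1\cosh(s-s_0)$, where $s_0$ is its minimum point. It follows that the nearest point projection of the segment to $\partial U_1$ has length at most $\pi\coth w_1$. So $d(p,p_0)\leq C$, and likewise $d(q,q_0)\leq C$. Summing over $a$ gives $|h_\sigma-m_\sigma|\leq C\,i(\alpha,\sigma)$.

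If $\sigma$ is a pants decomposition, each $a$ is a simple arc in a pair of pants. So $\beta_a$ is one of finitely many classes in that pair of pants, whose traces are polynomials in the traces of the cuffs. Thus $\ell_{\beta_a}\leq C$, which gives the last assertion.
\end{proof}

\begin{thm}\label{thm:growth}\textnormal{(Exponential growth)}
There is $C=C(S)$ with the following property. Suppose that a curve $\alpha$ has length at most $H$ along a geodesic $g:[a,b]\to\Teich(S)$, where $H\geq2$. Then $[a,b]$ can be divided into at most $C\log H$ intervals, each of which has a curve of length at most $2B$ throughout.
\end{thm}

\begin{proof}
The interval where $\ell_\alpha\leq2B$ is one piece. By convexity, the rest is a union of at most $C\log H$ intervals on each of which $L\leq\ell_\alpha\leq2L$ for some $L\geq2B$. Divide each of these into at most $4/\kappa+2$ intervals that are $\kappa L$-quiet for $\ell_\alpha$. We will choose $\theta>0$ and then $\kappa>0$, depending only on $S$. It suffices to divide one quiet interval $[u,v]$ into two pieces of the required kind.

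Call a curve $\beta$ {\it heavy} if $i(\alpha,\beta)\geq\theta L$. Let $t_*$ be the first time in $[u,v]$ at which a heavy curve has length at most $B$. If there is no such time, let $t_*=v$.

\begin{claim}
If $t_*>u$, then some curve has length at most $B$ throughout $[u,t_*]$.
\end{claim}

Let $P$ be a Bers pants decomposition of $g(u)$. It does not contain $\alpha$, and none of its curves is heavy. Suppose that the claim fails. Then each curve of $P$ first reaches length $B$ at a time before $t_*$. Number the curves $\gamma_1,\dots,\gamma_\xi$ so that these times satisfy $t_1\leq\dots\leq t_\xi$. Put $t_0=u$, $\sigma_j=\{\gamma_j,\dots,\gamma_\xi\}$ and $\sigma_{\xi+1}=\emptyset$. We write $m_j(t)$ for $m_{\sigma_j}(g(t))$.

Lemma \ref{lem:mass} gives $m_1(t_0)\leq C\theta L$. On $[t_{j-1},t_j]$ all curves of $\sigma_j$ have length at most $B$, so $\dot h_{\sigma_j}^2\leq CL\ddot\ell_\alpha$ there. Lemmas \ref{lem:quiet}(2) and \ref{lem:mass} give
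\begin{equation}\label{eq:peel1}
m_j(t_j)\leq m_j(t_{j-1})+C(\theta+\sqrt\kappa)L.
\end{equation}

At time $t_j$ the curve $\gamma_j$ has length $B>L_S$. So it is crossed by a curve $\beta$ of a Bers pants decomposition of $g(t_j)$. Since $t_j<t_*$, the curve $\beta$ is not heavy. An arc of $\beta$ cuts the collar of $\gamma_j$ into a disk with boundary of bounded length, and the lifts of this disk to $\HH$ have bounded diameter. The same arc cuts the part of $\alpha$ in the collar into at most $i(\alpha,\gamma_j)+i(\alpha,\beta)\leq2\theta L$ geodesic segments. Each lies in the disk, and so has bounded length. Therefore
\begin{equation}\label{eq:peel2}
m_{j+1}(t_j)\leq m_j(t_j)+C\theta L.
\end{equation}
Adding (\ref{eq:peel1}) and (\ref{eq:peel2}) over $j$ gives
$$L\leq\ell_\alpha(g(t_\xi))=m_{\xi+1}(t_\xi)\leq C_1(\theta+\sqrt\kappa)L,\qquad C_1=C_1(S).$$
Take $\theta=1/(4C_1)$ and $\kappa\leq\theta^2$. This is a contradiction, and the claim follows.

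\begin{claim}
If $t_*<v$, then some curve has length at most $B+1$ throughout $[t_*,v]$.
\end{claim}

Let $\beta$ be heavy with $\ell_\beta(g(t_*))\leq B$. As long as $\ell_\beta\leq B+1$, the geodesic $\alpha$ contains at least $\theta L$ disjoint arcs of length $w(B+1)$ centered on $\beta$. Lemma \ref{lem:rho} gives
$$\ddot\ell_\alpha\geq c\,\theta L\max_\beta\rho^2\qquad\text{and}\qquad\dot\ell_\beta^2\leq C\max_\beta\rho^2 .$$
By Lemma \ref{lem:quiet}(2), $\ell_\beta$ increases by at most $C\sqrt{\kappa/\theta}$ during this time. Choose $\kappa$ so that this is less than $1$. Then $\ell_\beta$ never reaches $B+1$. This proves the claim, and the theorem follows since $B+1\leq2B$.
\end{proof}

\begin{definition}\textnormal{(Number of pieces)}
For a geodesic $g$ and a compact interval $J$ in its domain, $N(J)$ is the least number of closed intervals into which $J$ can be divided so that each has a curve of length at most $2B+1$ throughout.
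\end{definition}

\begin{cor}\label{cor:growth}
Given $0<\epsilon\leq\epsilon_0$ and $K\geq1$ there is $C$ such that for every geodesic $g:[a,b]\to\Teich(S)$ and every curve $\alpha$,
$$N([a,b])\leq C\big(1+\Sigma_K(\alpha,g(a))+\Sigma_K(\alpha,g(b))\big).$$
\end{cor}

\begin{proof}
Move both ends of $g$ by Lemma \ref{lem:untwist}, and let $g':[a,b]\to\Teich(S)$ be the constant speed geodesic between the new points. By convexity, $\log\ell_\alpha$ is bounded along $g'$ by a multiple of the right hand side. Apply Theorem \ref{thm:growth} to $g'$. Since $d_{\WP}(g(t),g'(t))\leq r(2B,1)$, a curve of length at most $2B$ at $g'(t)$ has length at most $2B+1$ at $g(t)$.
\end{proof}

\section{Itinerary of geodesic segments}\label{sec:itinerary}

We prove Theorem \ref{thm:short}(1) and Theorem \ref{thm:nb} together, by induction on $\xi(S)$. Assume both for all surfaces of smaller positive complexity; for $\xi(S)=1$ nothing is assumed. It suffices to treat $\epsilon\leq\epsilon_0$. Fix such an $\epsilon$ and a geodesic $g:[a,b]\to\Teich(S)$. All constants in this section depend only on $S$ and $\epsilon$.

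\subsection{Drift}

\begin{definition}\textnormal{(Drift)}
For $W\subsetneq S$ and a closed interval $J\subseteq[a,b]$, let
$$\omega_W(J)=\sup\big\{d_W(g(s),g(t)) : [s,t]\subseteq J,\ \ell_{\partial W}\circ g\geq\epsilon\text{ on }[s,t]\big\},$$
with $\sup\emptyset=0$. Define $\omega_S(J)$ in the same way with no condition on lengths. Let
$$Q=\sup_{W\subsetneq S}\omega_W([a,b]).$$
\end{definition}

By Lemma \ref{lem:proj}(3) all these numbers are at most $C(1+b-a)$. They are integers, so the suprema are attained. Our goal is to bound $Q$ independently of $g$. The inductive hypothesis is used only in the next two lemmas.

\begin{lem}\label{lem:piece}\textnormal{(Drift on one piece)}
There is $A_0\geq1$ such that $N(J)=1$ implies $\omega_W(J)\leq A_0$ for all $W\subseteq S$.
\end{lem}

\begin{proof}
For $W=S$ use Lemma \ref{lem:proj}(1). Let $W\subsetneq S$, and suppose that $\ell_{\partial W}\geq\epsilon$ on $[s,t]\subseteq J$. Take $\delta$ from Lemma \ref{lem:stratum}. By Proposition \ref{prop:bounded} it suffices to bound $d_W(g(s),g(t))$ in two cases: when $t-s\leq1$, and when some curve $\gamma$ has length at most $\delta$ on $[s,t]$. Lemma \ref{lem:proj}(3) handles the first case, and Lemma \ref{lem:proj}(1) handles the second if $\gamma$ cuts $W$.

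Suppose that $\gamma$ does not cut $W$. Since $\delta<\epsilon$, we have $\partial W\neq\{\gamma\}$. So $W$ is neither the annulus about $\gamma$ nor a component of $S\setminus\gamma$. It is therefore a proper subsurface of a component $Y$ of $S\setminus\gamma$ with $1\leq\xi(Y)<\xi(S)$. Apply Lemma \ref{lem:stratum}(2), and then Theorem \ref{thm:short}(1) to $g_Y$ with $\epsilon/2$.
\end{proof}

In the next three lemmas $J=[s^-,s^+]\subseteq[a,b]$ and $s\in J$. We write $x=g(s^-)$, $z=g(s)$ and $y=g(s^+)$.

\begin{lem}\label{lem:excess}
Unless $W$ is an annulus whose core is shorter than $\epsilon$ at $z$,
$$e_W(x,z,y)\leq4\omega_W(J)+C.$$
\end{lem}

\begin{proof}
For $W=S$ this follows from (\ref{eq:excess}). If $\ell_{\partial W}(z)\geq\epsilon$, then by convexity $\ell_{\partial W}\geq\epsilon$ on $[s^-,s]$ or on $[s,s^+]$, and again (\ref{eq:excess}) applies.

Otherwise $W$ is non-annular, and it is a component of $S\setminus\partial W$. Let $[u,v]\ni s$ be the set of times in $J$ where $\ell_{\partial W}\leq\epsilon$. Lemma \ref{lem:stratum}(1) and Theorem \ref{thm:nb} for the surface $W$ give $e_W(g(u),z,g(v))\leq C$. Either $u=s^-$ or $d_W(x,g(u))\leq\omega_W(J)$, and similarly at $v$. So replacing $g(u)$ and $g(v)$ by $x$ and $y$ adds at most $4\omega_W(J)$ to the excess.
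\end{proof}

The drift of $S$ is not bounded by $Q$, so we need a separate estimate for its excess.

\begin{lem}\label{lem:excessS}
We have $e_S(x,z,y)\leq C(1+Q)^{2\xi}$.
\end{lem}

\begin{proof}
Let $G$ be a geodesic in $\C(S)$ from $\pi_S(x)$ to $\pi_S(y)$. It suffices to bound the distance from $\pi_S(z)$ to $G$. Call $t\in J$ {\it near} if a curve of $\mu(g(t))$ is within distance $1$ of $G$. The ends of $J$ are near. Let $u$ be the supremum of the near times $t\leq s$, and $v$ the infimum of the near times $t\geq s$. By Lemma \ref{lem:proj}(3), $\pi_S(g(u))$ and $\pi_S(g(v))$ are within $C$ of $G$. So we may assume that $u<s<v$.

We claim that $d_W(g(t),g(t'))\leq C(1+Q)$ for all $t,t'\in[u,v]$ and all proper non-annular $W$. This is clear if $\ell_{\partial W}\geq\epsilon$ on $[u,v]$. Otherwise $\partial W$ lies in the Bers marking at a time that is not near. Then every vertex of $G$ cuts $W$, and $d_W(x,y)\leq M$ by Theorem \ref{thm:bgi}. Lemma \ref{lem:excess}, with $g(t)$ in place of $z$, gives $d_W(x,g(t))\leq M+4Q+C$ for all $t\in J$. This proves the claim.

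By the claim, Lemma \ref{lem:count} and (\ref{eq:dsf}),
$$|t-t'|\leq C(1+Q)^{\xi}\big(1+d_S(g(t),g(t'))\big)\qquad\text{for }t,t'\in[u,v].$$
Together with Lemma \ref{lem:proj}(3), this says that $\pi_S\circ g|_{[u,v]}$ is a $(\Lambda,C)$-quasi-geodesic with $\Lambda=C(1+Q)^\xi$. In a $\delta_0$-hyperbolic geodesic space, such a path lies within $92\Lambda^2(C+\delta_0)$ of a geodesic joining its ends \cite[Theorem 1.1]{gs}. That geodesic lies within $C$ of $G$, and the lemma follows.
\end{proof}

\subsection{Two bounds for the distance from the boundary}

\begin{lem}\label{lem:two}
There are $K$ and $C$ with the following property. Let $Z\subsetneq S$ and $\alpha\in\partial Z$. If $d_Z(x,z)>2M$ and $d_Z(z,y)>2M$, then
$$\Sigma_K(\alpha,z)\leq C\,N(J)\qquad\text{and}\qquad\Sigma_K(\alpha,z)\leq C(1+Q)^{3\xi}.$$
\end{lem}

\begin{proof}
Lemmas \ref{lem:center} and \ref{lem:excess} give
\begin{equation}\label{eq:alphaz}
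d_W(\alpha,z)\leq2\omega_W(J)+C\qquad\text{for all }W\in\mathcal{W}(\alpha,z).
\end{equation}
We will take $K>2M$. For proper $W$ the right hand side is at most $2Q+C$. Lemmas \ref{lem:center} and \ref{lem:excessS} give $d_S(\alpha,z)\leq C(1+Q)^{2\xi}$. Since $\mathcal{W}(\alpha,z)$ contains every non-annular subsurface cut by $\alpha$, Lemma \ref{lem:count} shows that $\Sigma_K(\alpha,z)$ has at most $C(1+Q)^{3\xi-1}$ non-zero terms. This proves the second bound.

For the first bound we adapt a standard proof of the lower bound in the distance formula; compare \cite{bhs}. Let $t_0,\dots,t_N$ be the end points of a division of $J$ into $N=N(J)$ pieces. Let $\mathcal{V}$ be the set of $W\in\mathcal{W}(\alpha,z)$ with $d_W(\alpha,z)\geq K$. Say that $t_j$ is {\it central} for $W\in\mathcal{V}$ if
$$d_W(\alpha,g(t_j))>2M\quad\text{and}\quad d_W(g(t_j),z)>2M.$$

\begin{claim}
Each $t_j$ is central for at most $M$ subsurfaces.
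\end{claim}

It is enough to show that $t_j$ is not central for two overlapping subsurfaces $W$ and $W'$. If it were, then $\alpha$, $g(t_j)$ and $z$ would be pairwise more than $2M$ apart in both curve complexes. At most one of the three is within $M$ of $\partial W'$ in $\C(W)$. By Theorem \ref{thm:beh} the other two are within $M$ of $\partial W$ in $\C(W')$, which is a contradiction.

\begin{claim}
If $K$ is large enough, each $W\in\mathcal{V}$ has at least $d_W(\alpha,z)/4A_0$ central times.
\end{claim}

For large $K$, (\ref{eq:alphaz}) gives $\omega_W(J)>0$. Let $[u,v]\subseteq J$ realize $\omega_W(J)$, and let $f(t)=d_W(g(u),g(t))$. List $u$, the times $t_j$ in $(u,v)$, and $v$ in order. Along this list $f$ goes from at most $M$ to $\omega_W(J)$. By Lemma \ref{lem:piece} it changes by at most $A_0$ at each step. So $f$ takes at least $\omega_W(J)/A_0-C$ distinct integer values at the times $t_j$. At a non-central time, $f$ is within $2M$ of $d_W(g(u),\alpha)$ or of $d_W(g(u),z)$. This accounts for at most $8M+2$ values. By (\ref{eq:alphaz}), the number of central times is therefore at least $d_W(\alpha,z)/2A_0-C_2$, where $C_2$ does not depend on $K$. The claim holds once $K\geq4A_0C_2$.
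\medskip

The two claims give $\Sigma_K(\alpha,z)\leq4A_0M(N+1)$.
\end{proof}

\subsection{Bounding the drift}

\begin{proof}[Proof of Theorem \ref{thm:short}(1),(2) and Theorem \ref{thm:nb}]
Assume that $Q$ is large. Choose $Z\subsetneq S$ and $[a',b']\subseteq[a,b]$ with $\ell_{\partial Z}\geq\epsilon$ on $[a',b']$ and $d_Z(g(a'),g(b'))=Q$. Fix $\alpha\in\partial Z$. By Lemma \ref{lem:proj}(3), the function $d_Z(g(a'),g(t))$ changes by a bounded amount on subintervals of $[a',b']$ of length at most $1$. So there are times $s_0<s_1<\dots<s_{2k}$ in $[a',b']$ with
\begin{equation}\label{eq:k}
k\geq cQ-C\qquad\text{and}\qquad d_Z(g(s_j),g(s_{j+1}))>\max\{A_0,2M\}.
\end{equation}
Let $n_j=N([s_j,s_{j+1}])$. Lemma \ref{lem:piece} gives $n_j\geq2$. For $0<j<2k$, Lemma \ref{lem:two} applied to $[s_{j-1},s_{j+1}]$ gives
\begin{equation}\label{eq:sj}
\Sigma_K(\alpha,g(s_j))\leq C\min\{n_{j-1}+n_j,\ (1+Q)^{3\xi}\}.
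\end{equation}

For $0\leq i\leq k$ put
$$R_i=\sum_{j=k-i}^{k+i-1}n_j.$$
Any division of $[s_{k-i},s_{k+i}]$ into pieces has at least $n_j-1\geq n_j/2$ division points inside each interval $(s_j,s_{j+1})$ that it covers. Hence $R_i\leq2N([s_{k-i},s_{k+i}])$. Now let $1\leq i\leq k-1$. Apply Corollary \ref{cor:growth} to $[s_{k-i},s_{k+i}]$, and use (\ref{eq:sj}) at both ends. Since
$$n_{k-i-1}+n_{k-i}+n_{k+i-1}+n_{k+i}=R_{i+1}-R_{i-1},$$
we obtain a constant $C_3$ with
$$R_i\leq C_3(R_{i+1}-R_{i-1})\qquad\text{and}\qquad R_i\leq C_3(1+Q)^{3\xi}.$$
The sequence $R_i$ is increasing and $R_1\geq1$. The first inequality gives $R_{i+1}\geq(1+1/C_3)R_{i-1}$. Therefore
$$(1+1/C_3)^{(k-3)/2}\leq R_{k-1}\leq C_3(1+Q)^{3\xi}.$$
By (\ref{eq:k}) the left hand side is exponential in $Q$. So $Q$ is bounded by a constant $A(S,\epsilon)$. This is Theorem \ref{thm:short}(1).

Theorem \ref{thm:nb} follows by taking $\epsilon=\epsilon_0$ in Lemmas \ref{lem:excess} and \ref{lem:excessS}. This completes the induction.

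Finally, if $\ell_{\partial Z}(g(t))\geq\epsilon$, then by convexity the same holds on all of $[a,t]$ or on all of $[t,b]$. So part (2) of Theorem \ref{thm:short} follows from part (1).
\end{proof}

\section{End invariants}\label{sec:ends}

We recall the definitions from \cite{bmm1} and \cite[\S 3.1]{mod}. Let $r$ be a ray that cannot be extended in $\Teich(S)$. An {\it ending measure} of $r$ is a projective limit of distinct curves taken from Bers pants decompositions along $r$. A {\it pinching curve} is a curve whose length tends to $0$ along $r$. The {\it ending lamination} is the union of the pinching curves and the supports of the ending measures. A ray of finite length has a pinching curve. A ray of infinite length has an ending measure, since by (\ref{eq:diststr}) each pants decomposition is Bers for only a bounded time.

The forward end invariant $\nu^+$ of a geodesic is a Bers marking of its forward end point, if it has one in $\overline{\Teich(S)}$; pinched curves get no transversal. Otherwise $\nu^+$ is the forward ending lamination. The invariant $\nu^-$ is defined in the same way. The projection of a lamination to $Z$ is formed from its closed leaves that cut $Z$ and its leaves that cross $\partial Z$. If a non-closed minimal component of $\nu^-$ or $\nu^+$ fills $Z$, one sets $d_Z(\nu^-,\nu^+)=\infty$. Otherwise the coefficient is defined when both projections are non-empty.

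\begin{prop}\label{prop:pinch}
Let $\lambda$ be a minimal component of the support of an ending measure of an infinite ray $r$. Let $Y$ be the subsurface filled by $\lambda$, which is an annulus if $\lambda$ is a curve. If $Y\neq S$, then every curve of $\partial Y$ is a pinching curve of $r$.
\end{prop}

\begin{proof}
Let $\beta_n$ be distinct Bers curves, at times $t_n$, converging projectively to the ending measure. Then $t_n\to\infty$. After passing to a subsequence, $\beta_n$ converges in the Hausdorff topology to a lamination containing $\lambda$.

The projections $\pi_Y(\beta_n)$ leave every bounded set. If $\lambda$ is a curve, this is because $\beta_n$ crosses it at angles tending to $0$. Otherwise the components of $\beta_n\cap Y$ accumulate on a minimal lamination filling $Y$, and this is the Kobayashi-Luo argument; see the proof of \cite[Proposition 4.6]{mm1}, and \cite{kl}.

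By Lemma \ref{lem:proj}(1), $d_Y(r(T),r(t_n))\to\infty$ for every $T$. Theorem \ref{thm:short}(1) now gives $\liminf_{t\to\infty}\ell_{\partial Y}(r(t))=0$. By convexity the limit is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}(3)]
Suppose that $\ell_{\partial Z}\geq\epsilon$ along $g$, where we may take $\epsilon\leq\epsilon_0$, and that $d_Z(\nu^-,\nu^+)$ is defined. By Proposition \ref{prop:pinch}, no component of $\nu^\pm$ fills $Z$. By part (1) and symmetry, it suffices to find $t$ with $d_Z(g(t),\nu^+)\leq C$ and then to enlarge $A$.

Suppose first that $\nu^+$ is a Bers marking of an end point. As in Lemma \ref{lem:proj}(2), it contains a curve of length at most $H_\epsilon$ that cuts $Z$. This curve has length at most $H_\epsilon+1$ near the end point, and Lemma \ref{lem:proj}(1) applies.

Suppose next that $\nu^+$ is an ending lamination. Its closed leaves are pinching curves by Proposition \ref{prop:pinch}. If one of them cuts $Z$, Lemma \ref{lem:proj}(1) applies again. Otherwise a leaf in the support of an ending measure crosses $\partial Z$. Take $\beta_n$ and $t_n$ as in the previous proof. Hausdorff convergence gives $d_Z(\beta_n,\nu^+)\leq C$ for large $n$ (see \cite[\S 2]{mod}). Hence $d_Z(g(t_n),\nu^+)\leq C$.
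\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bmm}]
We use the following consequence of the Length Bound Theorem of \cite{elc2} and of \cite[\S 9]{elc1}. For every $A$ there is $\epsilon'>0$ such that a curve shorter than $\epsilon'$ in a doubly degenerate manifold with ending laminations $\nu^\pm$ lies in $\partial Z$ for some $Z$, possibly an annulus, with $d_Z(\nu^-,\nu^+)>A$. So (1) follows from Theorem \ref{thm:short}(3).

A ray with no pinching curve is infinite, so it has an ending measure. By Proposition \ref{prop:pinch} the support of this measure fills $S$. This proves (2).
\end{proof}

\section{Behavior of geodesics in the moduli space}\label{sec:examples}

\subsection{Chains of subsurfaces with prescribed coefficients}\label{subsec:chain}
Let $\xi\geq3$. As in \cite{clm} and \cite[\S 7]{mod}, we compose high powers of partial pseudo-Anosov maps and control the result by the Behrstock Inequality. Theorem \ref{thm:short} allows us to use supports of complexity one.

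Fix a pants decomposition $P_0$. For $e\in P_0$, let $X_e$ be the component of $S\setminus(P_0-e)$ that contains $e$. Let $f_e$ be a partial pseudo-Anosov map supported on $X_e$. Then $d_{X_e}(e,f_e^ne)\geq c|n|$ by \cite[Proposition 4.6]{mm1}. Call distinct curves $e,e'\in P_0$ {\it adjacent} if they bound a common pair of pants. In that case $e'\in\partial X_e$ and $e\in\partial X_{e'}$. Choose a sequence $(e_i)_{i\in\mathbb{Z}}$ in $P_0$, of period $m$, which takes every value and whose consecutive terms are adjacent.

Let $n$ be a large integer, depending only on these choices. Given integers $n_i\geq n$, define for $i\in\mathbb{Z}$
$$F_0=\mathrm{id},\qquad F_i=F_{i-1}f_{e_i}^{n_i},\qquad P_i=F_iP_0,\qquad Y_i=F_{i-1}X_{e_i}=F_iX_{e_i}.$$
Thus $P_i$ is obtained from $P_{i-1}$ by replacing $\alpha_i=F_{i-1}e_i$ with $\beta_i=F_ie_i$. Both curves lie in $Y_i$, and $\partial Y_i\subset P_{i-1}\cap P_i$. By adjacency,
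\begin{equation}\label{eq:adjacent}
\alpha_i\in\partial Y_{i-1}\qquad\text{and}\qquad\beta_i\in\partial Y_{i+1}.
\end{equation}
So $Y_i\pitchfork Y_{i+1}$, and $D_i=d_{Y_i}(\partial Y_{i-1},\partial Y_{i+1})\geq cn_i$. In particular we may assume that $D_i>3M$.

\begin{lem}\label{lem:chain}
For $i<j\leq k$ we have
\begin{equation}\label{eq:chain}
d_{Y_j}(P_i,\partial Y_{j-1})\leq M\qquad\text{and}\qquad d_{Y_j}(P_k,\partial Y_{j+1})\leq M.
\end{equation}
Moreover $(P_i)$ is a quasi-geodesic in $\C(S)$.
\end{lem}

\begin{proof}
Suppose that a multi-curve $\sigma$ cuts $Y_j$ and $d_{Y_j}(\sigma,\partial Y_{j+1})>M$. Then $\sigma$ crosses $\partial Y_{j+1}$, so it cuts $Y_{j+1}$. Theorem \ref{thm:beh} gives $d_{Y_{j+1}}(\sigma,\partial Y_j)\leq M$, and hence $d_{Y_{j+1}}(\sigma,\partial Y_{j+2})>M$. By induction, $\sigma$ cuts $Y_l$ and $d_{Y_l}(\sigma,\partial Y_{l-1})\leq M$ for all $l>j$. The same holds with the order of indices reversed. Since $P_i$ contains $\partial Y_i$ and $\partial Y_{i+1}$, this gives (\ref{eq:chain}).

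A curve that cuts $Y_j$ is more than $M$ from one of $\partial Y_{j\pm1}$ in $\C(Y_j)$. So it cuts all $Y_l$ on one side of $j$. Hence the indices $j$ for which a given curve $\gamma$ does not cut $Y_j$ form an interval. This interval has fewer than $m$ elements. Indeed, suppose that $\gamma$ cuts none of $Y_{i+1},\dots,Y_{i+m}$. Then $F_i^{-1}\gamma$ is fixed successively by $f_{e_{i+1}},f_{e_{i+2}},\dots$, and it cuts no $X_e$. This is impossible, because it equals or crosses some $e\in P_0$.

By (\ref{eq:chain}) and Theorem \ref{thm:bgi}, for each $i<j\leq k$ a geodesic from $P_i$ to $P_k$ has a vertex that does not cut $Y_j$. So $d_S(P_i,P_k)\geq(k-i)/m-1$. Consecutive $P_i$ share a curve, which gives the upper bound.
\end{proof}

By \cite{kl}, $P_i$ converges as $i\to\infty$ to a point of the Gromov boundary of $\C(S)$, that is, to a minimal filling lamination $\lambda$. Let $g$ be a geodesic such that $\pi_S(g(T_k))\to\lambda$ for some times $T_k\to\infty$. Say that the index $j$ is {\it traversed} by $g$ if $d_{Y_j}(g(s),\partial Y_{j-1})\leq2M$ for some $s$.

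\begin{prop}\label{prop:many}\textnormal{(Prescribed itinerary)}
There are times $t_j$, defined for the traversed indices, such that $t_j<t_{j+1}$ whenever both are defined, and $t_j\to\pm\infty$ as $j\to\pm\infty$. For every $\epsilon>0$ there is $n(\epsilon)$ with the following property. If all $l$ with $|l-j|\leq m$ are traversed and satisfy $n_l\geq n(\epsilon)$, then $\sys_{\xi-2}(g(t))<\epsilon$ for all $t\in[t_j,t_{j+1}]$.
\end{prop}

\begin{proof}
Let $j$ be traversed, with $s$ as in the definition. For large $k$, a geodesic from $\pi_S(g(T_k))$ to $P_k$ is far from $\partial Y_j$. So Theorem \ref{thm:bgi} and (\ref{eq:chain}) give $d_{Y_j}(g(T_k),\partial Y_{j+1})\leq2M$. By Lemma \ref{lem:proj}(3) there is $t_j>s$ with
$$d_{Y_j}(g(t_j),\partial Y_{j-1})\geq D_j/3\qquad\text{and}\qquad d_{Y_j}(g(t_j),\partial Y_{j+1})\geq D_j/3.$$
Theorem \ref{thm:short}(2) gives $n(\epsilon)$ such that
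\begin{equation}\label{eq:tj}
\ell_{\partial Y_j}(g(t_j))<\epsilon\qquad\text{whenever }n_j\geq n(\epsilon).
\end{equation}

If $j+1$ is also traversed, Theorem \ref{thm:beh} gives $d_{Y_j}(g(t_{j+1}),\partial Y_{j+1})\leq M$. By Theorem \ref{thm:nb} on $[t_{j+1},T_k]$, we have $d_{Y_j}(g(t),\partial Y_{j+1})\leq C$ for all $t\geq t_{j+1}$. Since $n$ is large, $t_j<t_{j+1}$. We may assume that $n\geq n(\epsilon_0)$, so that $\partial Y_j\subset\mu(g(t_j))$. Then the $t_j$ leave every compact interval, by Lemma \ref{lem:chain}. The induction in that lemma also shows that the successor of a traversed index is traversed. This gives the assertion about limits.

Now let $e\in P_0$ be different from $e_j$ and $e_{j+1}$. There are $\xi-2$ such curves. Let $i<j$ and $k>j+1$ be the nearest indices with $e_i=e_k=e$. Then $F_je=\beta_i=\alpha_k$. By (\ref{eq:adjacent}) and (\ref{eq:tj}), this curve is shorter than $\epsilon$ at the times $t_{i+1}\leq t_j$ and $t_{k-1}\geq t_{j+1}$. By convexity it is shorter than $\epsilon$ on $[t_j,t_{j+1}]$.
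\end{proof}

\subsection{An upper bound on the number of short curves}
We use the following consequence of Wolpert's Geodesic Limit Theorem \cite{wols}, as strengthened in \cite[Theorem 4.5]{mod}. Let $\zeta_k:[0,T]\to\Teich(S)$ be geodesics. After passing to a subsequence there are multi-curves $\tau_k$, possibly empty, with two properties. First, $\ell_{\tau_k}(\zeta_k(t))\to0$ for every $t$. Second, for all but finitely many $t$, the lengths at $\zeta_k(t)$ of the curves not in $\tau_k$ are bounded below independently of $k$. In the notation of that theorem, $\tau_k=\psi_k^{-1}(\hat\tau)$.

\begin{prop}\label{prop:sharp}
Let $\xi\geq2$. There is $\epsilon_1>0$ such that, if $\sys_{\xi-1}\leq\epsilon_1$ along an infinite ray or a bi-infinite geodesic, then some curve has bounded length along all of it.
\end{prop}

\begin{proof}
Fix $\delta\leq\epsilon_0$ with $2(2\pi\xi\delta)^{1/2}<1$. By (\ref{eq:diststr}), at most $\xi-1$ curves can have length at most $\delta$ throughout a time interval of length $1$.

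For small $\epsilon_1$, every segment of length $2$ along which $\sys_{\xi-1}\leq\epsilon_1$ has $\xi-1$ curves of length at most $\delta$ throughout. Otherwise take counterexamples $\zeta_k$ with $\epsilon_1\to0$, and let $\tau_k$ be as above. By the second property, $\tau_k$ eventually has at least $\xi-1$ components. By the first property and convexity, its length tends to $0$ uniformly. This is a contradiction.

So for each integer $j$ with $[j,j+2]$ in the domain, there is a multi-curve $\sigma_j$ with $\xi-1$ components, all of length at most $\delta$ on $[j,j+2]$. The first paragraph, applied to $[j+1,j+2]$, gives $\sigma_j=\sigma_{j+1}$.
\end{proof}

\subsection{Divergent geodesic rays}

\begin{proof}[Proof of Theorem \ref{thm:div}]
Take $n_i=n$ for $i\leq0$, and choose $n_i\in\{in,(i+1)n\}$ for $i\geq1$. Different choices give different laminations $\lambda$. Indeed, if two choices first differ at $j$, they have the same $Y_j$, and the two curves $\beta_j$ are at least $cn$ apart in $\C(Y_j)$. By (\ref{eq:chain}) and Theorem \ref{thm:bgi}, the two sequences $(P_k)$ then have different limits.

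Fix $x\in\Teich(S)$. We obtain a ray from $x$ with ending lamination $\lambda$ as in \cite[\S 4]{bm} and \cite[\S 8.1]{mod}. Choose $\gamma_k\in P_k$ and points $x_k$ with $\ell_{\gamma_k}(x_k)\leq1$. Then $d_{\WP}(x,x_k)\to\infty$. After passing to a subsequence, $\gamma_k/\ell_{\gamma_k}(x)$ converges to a measured lamination $\mathcal{L}$ supported on $\lambda$ \cite{kl}, and the initial vectors of the segments from $x$ to $x_k$ converge. Let $r$ be the maximal ray with the limiting initial vector. By convexity and continuity, $\ell_{\mathcal L}\leq1$ along $r$. Since $\lambda$ crosses every curve, the collar lemma shows that $r$ has no pinching curve, so $r$ is infinite. The collar lemma also bounds $i(\mathcal{L},\beta)$ for all Bers curves $\beta$ along $r$. Hence every ending measure has zero intersection with $\mathcal L$, and is supported on $\lambda$. So $\lambda$ is the ending lamination of $r$, and by \cite{kl} we have $\pi_S(r(T_k))\to\lambda$ for some $T_k\to\infty$.

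For large $j$, Theorem \ref{thm:bgi} gives $d_{Y_j}(x,P_0)\leq M$, so $j$ is traversed by $r$. Since $n_j\to\infty$, Proposition \ref{prop:many} gives $\sys_{\xi-2}(r(t))\to0$. This produces uncountably many rays from $x$. As $\Mod(S)$ is countable, there are uncountably many in the moduli space as well.

Conversely, a ray with minimal filling ending lamination has unbounded projection to $\C(S)$. By Lemma \ref{lem:proj}(1), no curve has bounded length along it. Proposition \ref{prop:sharp}, applied to its tails, gives $\limsup\sys_{\xi-1}(r(t))\geq\epsilon_1$.
\end{proof}

\subsection{Closed geodesics}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Take all $n_i$ equal to one integer that is at least $\max\{n,n(\epsilon)\}$. Then $\varphi=F_m$ satisfies $\varphi P_i=P_{i+m}$. By Lemma \ref{lem:chain} it has unbounded orbits in $\C(S)$, so it is pseudo-Anosov. It has a WP axis $g$ in $\Teich(S)$ \cite{dw,wols}, which projects to a closed geodesic.

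The distance $d_S(\varphi^kg(0),P_{km})$ does not depend on $k$. Letting $k\to\infty$ shows that $\pi_S(\varphi^kg(0))\to\lambda$. Letting $k\to-\infty$ and using Theorem \ref{thm:bgi} and (\ref{eq:chain}) shows that every index is traversed. By Proposition \ref{prop:many}, $\sys_{\xi-2}<\epsilon$ along all of $g$. This function has a positive minimum on each closed geodesic. So repeating the construction with $\epsilon\to0$ gives infinitely many distinct closed geodesics.

Finally, a strictly convex function on $\mathbb{R}$ is unbounded. So no curve has bounded length along a lift of a closed geodesic. Proposition \ref{prop:sharp} then gives a point on it where $\sys_{\xi-1}>\epsilon_1$.
\end{proof}

\begin{thebibliography}{BMM11}

\bibitem[Beh06]{beh} J. Behrstock, {\it Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BHS19]{bhs} J. Behrstock, M. Hagen and A. Sisto, {\it Hierarchically hyperbolic spaces II: Combination theorems and the distance formula}, Pacific J. Math. 299 (2019).

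\bibitem[Bro03]{br} J. Brock, {\it The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BCM12]{elc2} J. Brock, R. Canary and Y. Minsky, {\it The classification of Kleinian surface groups, II: The Ending Lamination Conjecture}, Ann. of Math. 176 (2012).

\bibitem[BM08]{bm} J. Brock and H. Masur, {\it Coarse and synthetic Weil-Petersson geometry: quasi-flats, geodesics and relative hyperbolicity}, Geom. Topol. 12 (2008).

\bibitem[BMM10]{bmm1} J. Brock, H. Masur and Y. Minsky, {\it Asymptotics of Weil-Petersson geodesics I: ending laminations, recurrence, and flows}, Geom. Funct. Anal. 19 (2010); arXiv:0802.1370.

\bibitem[BMM11]{bmm2} J. Brock, H. Masur and Y. Minsky, {\it Asymptotics of Weil-Petersson geodesics II: bounded geometry and unbounded entropy}, Geom. Funct. Anal. 21 (2011).

\bibitem[BMo15]{brmod} J. Brock and B. Modami, {\it Recurrent Weil-Petersson geodesic rays with non-uniquely ergodic ending laminations}, Geom. Topol. 19 (2015).

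\bibitem[Bus92]{buser} P. Buser, {\it Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CR07]{cr} Y.-E. Choi and K. Rafi, {\it Comparison between Teichm\"uller and Lipschitz metrics}, J. Lond. Math. Soc. 76 (2007).

\bibitem[CRS08]{crs} Y.-E. Choi, K. Rafi and C. Series, {\it Lines of minima and Teichm\"uller geodesics}, Geom. Funct. Anal. 18 (2008).

\bibitem[CLM12]{clm} M. Clay, C. Leininger and J. Mangahas, {\it The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. 6 (2012).

\bibitem[DW03]{dw} G. Daskalopoulos and R. Wentworth, {\it Classification of Weil-Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem[GS19]{gs} S. Gou\"ezel and V. Shchur, {\it A corrected quantitative version of the Morse lemma}, J. Funct. Anal. 277 (2019).

\bibitem[Kla99]{kl} E. Klarreich, {\it The boundary at infinity of the curve complex and the relative Teichm\"uller space}, preprint (1999); Groups Geom. Dyn. 16 (2022).

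\bibitem[Mas76]{masur} H. Masur, {\it Extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).

\bibitem[MM99]{mm1} H. Masur and Y. Minsky, {\it Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM00]{mm2} H. Masur and Y. Minsky, {\it Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Min10]{elc1} Y. Minsky, {\it The classification of Kleinian surface groups, I: Models and bounds}, Ann. of Math. 171 (2010).

\bibitem[MMo21]{bottle} Y. Minsky and B. Modami, {\it Bottlenecks for Weil-Petersson geodesics}, Adv. Math. 381 (2021); arXiv:2001.11476.

\bibitem[Mod15]{mod} B. Modami, {\it Prescribing the behavior of Weil-Petersson geodesics in the moduli space of Riemann surfaces}, J. Topol. Anal. 7 (2015); arXiv:1212.0051.

\bibitem[Raf05]{rshort} K. Rafi, {\it A characterization of short curves of a Teichm\"uller geodesic}, Geom. Topol. 9 (2005).

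\bibitem[Raf14]{rhyp} K. Rafi, {\it Hyperbolicity in Teichm\"uller space}, Geom. Topol. 18 (2014).

\bibitem[Wat16]{wat} Y. Watanabe, {\it Intersection numbers in the curve graph with a uniform constant}, Topology Appl. 204 (2016); arXiv:1502.06367.

\bibitem[Wlf12]{wolf} M. Wolf, {\it The Weil-Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. 91 (2012).

\bibitem[Wol87]{woln} S. Wolpert, {\it Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987).

\bibitem[Wol03]{wols} S. Wolpert, {\it Geometry of the Weil-Petersson completion of Teichm\"uller space}, Surv. Differ. Geom. VIII, International Press, 2003.

\bibitem[Wol08]{wolb} S. Wolpert, {\it Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. 79 (2008); arXiv:math/0701556.

\end{thebibliography}

\end{document}
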